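# Kähler–Einstein edge metrics with small cone angle: existence and limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the existence of Kähler–Einstein edge metrics of small angle on an asymptotically log Fano manifold is governed by the base of its anti-log-canonical fibration. If the base is uniformly K-stable, the metrics exist. They collapse to a twisted Kähler–Einstein metric on the base, and their rescalings converge to the Tian–Yau metrics on the fibres. This proves the existence and convergence parts of the Cheltsov–Rubinstein conjecture, under a hypothesis whose non-strict form is known to be necessary.

## 1. Introduction

Let $X$ be a complex projective manifold of dimension $n$. Let $D$ be a smooth irreducible divisor such that $-K_X-(1-\beta)D$ is ample for all small $\beta>0$. Throughout, $\beta$ is rational. By the base point free theorem, $-(K_X+D)=f^*L$ for a contraction $f:X\to Z$ and an ample line bundle $L$. Put $m=\dim Z$ and $d=n-m$.

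Cheltsov and Rubinstein [CR, Conjecture 1.11] made the following predictions about Kähler–Einstein edge (KEE) metrics of small angle $2\pi\beta$ along $D$.

- (i) They do not exist if $d=0$.
- (ii) They exist if $d>0$.
- (iii) As $\beta\to0$ they converge, in an appropriate sense, to a generalized Kähler–Einstein metric that is Calabi–Yau along the general fibres.
- (iv) For $0<m<n$, the $\alpha$-invariants tend to $\min\{1,\alpha(X,f^*L),\alpha(D,-K_D)\}$.

**Previous results.** Fujita [F1] proved (i). For $m=0$, part (ii) is due to Berman and to Jeffres–Mazzeo–Rubinstein [JMR], and (iii) to Biquard–Guenancia [BG]. Existence on surfaces was settled in [CR, CRZ, FLSZZ, F2], and (iv) on surfaces in [CR]. Fujita–Liu–Süß–Zhang–Zhuang [FLSZZ] showed that (ii) is false as stated: the base must be K-semistable as a generalized pair, and this does not suffice. For klt pairs fibred over a curve, Hattori [H] computed the adiabatic limit of the $\delta$-invariant. For $0<m<n$, I know of no general existence theorem beyond surfaces, and no general convergence theorem.

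### Stability

The algebraic results allow singularities and arbitrary boundaries. Let $(X,\Delta)$ be a projective lc pair. Let $\Gamma\ge0$ be $\mathbb Q$-Cartier, with $(X,\Delta-\beta\Gamma)$ a klt pair for small $\beta>0$. Let $f:X\to Z$ be a contraction, $L$ ample on $Z$, and $H$ an $f$-ample $\mathbb Q$-divisor. Put
$$L_\beta=f^*L+\beta H,\qquad \delta_\beta=\inf_v\frac{A_{X,\Delta}(v)+\beta v(\Gamma)}{S(L_\beta;v)}.$$
Here $v$ runs over divisorial valuations, $A$ is the log discrepancy, and $S(M;v)=\operatorname{vol}(M)^{-1}\int_0^\infty\operatorname{vol}(M-xv)\,dx$. We write $T(M;v)$ for the pseudoeffective threshold.

Let $K=\mathbb C(Z)$. For a prime divisor $P$ over $Z$, set
$$A_Z(P)=\min\{A_{X,\Delta}(v):v|_K=\operatorname{ord}_P\},\qquad \delta_Z=\inf_P\frac{A_Z(P)}{S(L;P)}.$$
This is the $\delta$-invariant of the generalized pair given by the canonical bundle formula, as in [FLSZZ].

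Let $\delta_{\rm gen}$ be the infimum of $v(\Gamma)/S(H_K;v)$ over the lc places of the generic fibre $(X_K,\Delta_K)$. Define $\delta_{\rm geo}$ in the same way over $\overline K$. Empty infima are $+\infty$.

**Theorem A.** *As $\beta\to0$,*
$$\min\{\delta_Z,\delta_{\rm geo}\}\le\liminf\delta_\beta\le\limsup\delta_\beta\le\min\{\delta_Z,\delta_{\rm gen}\}.$$
*In particular, if $(X,\Delta)$ is klt, then $\delta(X,\Delta;L_\beta)\to\delta_Z$ for a base of any dimension.*

Suppose that $(X,\Delta-\beta\Gamma)$ is log Fano for all small $\beta>0$. Then $-(K_X+\Delta)$ is semiample. We write it as $f^*L$ and take $H=\Gamma$.

**Theorem B.** *In this situation, $\liminf\delta_\beta>1$ if and only if $\min\{\delta_Z,\delta_{\rm gen}\}>1$. In that case $(X,\Delta-\beta\Gamma)$ is Kähler–Einstein for all small $\beta$. If the minimum is less than $1$, the pair is K-unstable for all small $\beta$.*

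*For a smooth pair $(X,D)$ as above with $d\ge1$, we have $\delta_{\rm gen}=d+1$. So small angle KEE metrics exist if $\delta_Z>1$, and do not exist if $\delta_Z<1$. If $d\ge2$, then $\lim\delta_\beta=\min\{d+1,\delta_Z\}$ and (iv) holds.*

### The limit

Return to a smooth pair $(X,D)$. Let $Z^\circ\subset Z_{\rm reg}$ be the open set over which $X$ and $D$ are smooth. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix a hermitian metric on $\mathcal O(D)$ with curvature $\eta$, scaled so that $t=-\log|s_D|^2>0$, and put $\tau=\beta t$.

By Yau's theorem there is a smooth form $\eta_{CY}=\eta+dd^c\rho$ on $f^{-1}(Z^\circ)$ that is Kähler and Ricci-flat on each $D_z$. Let $U$ be the solution of
$$U'=(1-e^{-U})^{1/(d+1)},\qquad U(0)=0,$$
that is positive on $(0,\infty)$. Then $U-\tau$ is bounded and $(d+1)U'^{\,d-1}U''=e^{-U}$.

**Theorem C.** *Suppose $0<m<n$ and $\delta_Z>1$. The KEE metrics $\omega_\beta\in c_1(L_\beta)$ behave as follows as $\beta\to0$.*

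1. *They have uniformly bounded potentials and converge as currents to $f^*\omega_Z$. Here $\omega_Z$ is Kähler on $Z^\circ$ and satisfies $\operatorname{Ric}\omega_Z=\omega_Z+\omega_{WP}$ there, with $\omega_{WP}$ the Weil–Petersson form of $D\to Z$.*
2. *Put $\widehat\omega_\beta=f^*\omega_Z+\beta U'(\tau)\eta_{CY}+\beta^2U''(\tau)\,dt\wedge d^ct$. For every $\varepsilon>0$, the proportion of the volume of $\omega_\beta$ on which $(1-\varepsilon)\widehat\omega_\beta\le\omega_\beta\le(1+\varepsilon)\widehat\omega_\beta$ tends to $1$.*
3. *The forms $\beta^{-1-1/d}\omega_\beta|_{X_z}$ converge in $L^1_{\rm loc}(X_z\setminus D_z)$ to the suitably scaled Tian–Yau metric, in measure with respect to $z\in Z^\circ$. For $d=1$ this metric is a flat cylinder.*

For example, let $D\subset\mathbb P^1\times\mathbb P^d$ be a Lefschetz pencil of hypersurfaces of degree $d+1\ge3$. Then $\delta_Z=2\min_z\operatorname{lct}(D;D_z)=2$, so Theorem C applies.

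We do not decide the borderline case $\delta_Z=1$, where both existence and non-existence occur [FLSZZ]. We also do not claim smooth convergence.

The main algebraic tool is a Wronskian, used as in Diophantine approximation. The analysis borrows the Calabi ansatz, used for $m=0$ in [BG], and the Ricci iteration of Rubinstein and Keller. It also uses the arithmetic–geometric mean argument familiar from collapsing Calabi–Yau metrics.

## 2. A Wronskian estimate

Constants $C$ are independent of $\beta$ and $v$.

Let $Y\to X$ be a log resolution of $(X,\Delta+\Gamma)$, with crepant boundary $\Delta_Y$ for $\Delta$. Let $\Theta$ be the sum of the components of coefficient $1$, and put $a(v)=A_{Y,\Theta}(v)$. We have $\Delta_Y\le\Theta+(1-c)\Theta'$ for some $c>0$, with $\Theta+\Theta'$ reduced snc. Hence
$$a(v)\le C A_{X,\Delta}(v).\tag{1}$$

Assume in this section that every stratum of $\Theta$ dominates $Z$. Given $v$, consider the smallest stratum containing its centre, allowing $Y$ itself. Let $v_0$ be the monomial valuation along that stratum with weights $v(\Theta_i)$. It is either trivial or an lc place of the generic fibre, and $v(\Gamma)\ge v_0(\Gamma)$.

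Let $\bar v_0$ be an extension of $v_0$ to $X_{\overline K}$, and let $w=v|_K$. For trivial valuations, $S=0$.

**Proposition 1.** *For all small $\beta$ and all $v$,*
$$S(L_\beta;v)\le S(L;w)+(1+C\beta)\beta S(H_{\overline K};\bar v_0)+C\beta\,a(v),\tag{2}$$
$$S(L_\beta;v)\le(1+C\beta)\beta S(H_K;v_0)+C\,a(v).\tag{3}$$

Write $L_\beta=(1-c\beta)f^*L+\beta(H+cf^*L)$ and rescale. We may then assume that $L$ and $H$ are very ample.

Cover $Y$ by finitely many affine charts that trivialize $L$ and $H$ and carry étale coordinates adapted to $\Theta$. Embed each chart in an affine space, so that its regular functions have a degree. By finite generation, sections of $kf^*L+eH$ have degree at most $C(k+e)$.

**Lemma 2.** *If $\xi$ is a section of $T_Y(-\log\Theta)$ near the centre of $v$, then $v(\xi g)\ge v(g)-a(v)$ for every rational function $g$.*

*Proof.* Let $v=\operatorname{ord}_P$, with $P=\{x=0\}$ on a smooth model $Y'$. At the generic point of $P$, the determinant of $\Omega_Y(\log\Theta)\otimes\mathcal O_{Y'}\to\Omega_{Y'}(\log P)$ vanishes to order $a(v)$. By Cramer's rule, $x^{a(v)}\xi$ is a logarithmic vector field on $Y'$. Such a field does not lower $\operatorname{ord}_P$. ∎

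Take a closed point of a chart and centre the coordinates there. Let $y_1,\dots,y_p$ define the components of $\Theta$ through it, and let $y'$ be the remaining coordinates. Positive weights on $y_1,\dots,y_p$ define initial forms in $\mathbb C[[y']][y_1,\dots,y_p]$.

Call $\sum g_I(y')y^I$ *$q$-bounded* if its degree in $y_1,\dots,y_p$ is at most $q$ and some $g_I$ has order at most $q$.

**Lemma 3.**

(a) *If $g\ne0$ has degree at most $q$, then $\operatorname{in}(g)$ is $Cq$-bounded, with $C$ independent of the point and the weights.*

(b) *If $G$ is $q$-bounded, then $QG=y^I\cdot(\text{unit})$ for some $I$ and some constant-coefficient polynomial $Q$ of degree at most $(n+1)q$ in the $y_i\partial_{y_i}$ and $\partial_{y'_j}$.*

*Proof.* (a) Project the divisor of $g$ by the étale map $y$ and apply Bézout's theorem. This shows that $g$ locally divides a nonzero polynomial $N(y)$ of degree at most $Cq$. So $\operatorname{in}(g)$ divides $\operatorname{in}(N)$. Now compare degrees and lexicographically leading coefficients.

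(b) Choose $I$ with $\operatorname{ord}g_I\le q$. The operator $\prod_{i\le p}\prod_{0\le l\le q,\,l\ne I_i}(y_i\partial_{y_i}-l)$ kills all other terms. Then differentiate in $y'$. ∎

Both lemmas hold over any algebraically closed field of characteristic zero.

Apply Lemma 3 at a general point of the centre of $v$. Since $Q$ preserves weights, $Qg$ is $y^I$ times a unit, modulo monomials of larger weight. So $v(Qg)=v_0(g)$. Lemma 2 now gives an Izumi-type inequality:
$$v(g)\le v_0(g)+C\deg(g)\,a(v).\tag{4}$$

Fix a chart meeting the centre of $v$. Fix generators $\xi_1,\dots,\xi_l$ of the module of logarithmic vector fields on it that annihilate $K$. For $e\gg0$, choose $e_1,\dots,e_r\in H^0(X,eH)$ forming a $K$-basis of $V=H^0(X_K,eH)$. Put
$$\lambda_j=\sup\Big\{v\Big(e_j+\sum_{i<j}c_ie_i\Big):c_i\in K\Big\}.$$
We write $\operatorname{wt}$ for the sum of the jumping numbers of a valuation on a vector space.

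**Lemma 4.** $\sum_j\lambda_j\le\operatorname{wt}_{\bar v_0}(V\otimes\overline K)+Cer\,a(v)$.

*Proof.* Fix a general $\overline K$-point of the centre of $\bar v_0$, with adapted coordinates on $Y_{\overline K}$. Only finitely many strata and charts occur, so these choices are uniform in $v$.

The initial forms of elements of $V\otimes\overline K$ span an $r$-dimensional space. By Lemma 3(a), applied to homogeneous components, each of its nonzero elements is $Ce$-bounded. By Lemma 3(b), this space is separated by the functionals
$$G\mapsto(QG)(y_1=\dots=y_p=1,\ y'=0),$$
where $Q$ runs over monomials of degree at most $Ce$ in the coordinate logarithmic vector fields. Choose $r$ independent ones, $Q_1,\dots,Q_r$. Computing in a basis adapted to $\bar v_0$ gives
$$\bar v_0(\det(Q_ie_j))=\operatorname{wt}_{\bar v_0}(V\otimes\overline K).$$

Each $Q_i$ is a combination, with locally regular coefficients, of words of length at most $Ce$ in the $\xi$'s. By multilinearity, some Wronskian $W=\det(P_ie_j)$ in such words satisfies $v_0(W)\le\operatorname{wt}_{\bar v_0}(V\otimes\overline K)$.

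The $P_i$ are $K$-linear, so $W$ is unchanged on replacing each $e_j$ by $e_j+\sum_{i<j}c_ie_i$. Lemma 2 therefore gives $\sum\lambda_j\le v(W)+Cer\,a(v)$. Finally $\deg W\le Cer$, so (4) applied to $W$ completes the proof. ∎

*Proof of Proposition 1.* Let $k$ be large and divisible, and put $e=k\beta$. Set
$$M=\bigoplus_jH^0(Z,kL)\,e_j\subset H^0(X,kL_\beta).$$
Since $L_\beta^n=\binom nd\beta^d(L^m)(H_K^d)(1+O(\beta))$, we have
$$\lim_{k\to\infty}\dim M/h^0(kL_\beta)\ge1-C\beta.\tag{5}$$

If $a_j\neq0$, then $v(\sum_{i\le j}a_ie_i)\le w(a_j)+\lambda_j$. Filtering $M$ by $j$ therefore gives
$$\operatorname{wt}_v(M)\le r\operatorname{wt}_wH^0(kL)+h^0(kL)\sum_j\lambda_j.$$

The jumping numbers on $H^0(kL_\beta)/M$ are at most $kT(L_\beta;v)$. By (4) and restriction to the generic fibre,
$$T(L_\beta;v)\le\beta T(H_K;v_0)+Ca(v)\le(d+1)\beta S(H_K;v_0)+Ca(v).$$
Also $S(H_K;v_0)\le S(H_{\overline K};\bar v_0)$. Add the two contributions, divide by $k\,h^0(kL_\beta)$, and let $k\to\infty$. Lemma 4 and (5) give (2).

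For the valuation $v_0$ itself, $w$ is trivial and $\sum\lambda_j=\operatorname{wt}_{v_0}(V)$. The same count gives $S(L_\beta;v_0)\le(1+C\beta)\beta S(H_K;v_0)$. Together with (4), this gives (3). ∎

## 3. Proofs of Theorems A and B

**Lower bound.** If a stratum of $\Theta$ does not dominate $Z$, then $\delta_Z=0$ and there is nothing to prove. Otherwise we may assume that $\delta_Z$ and $\delta_{\rm geo}$ are positive. Then (1) and (2) give
$$S(L_\beta;v)\le(\delta_Z^{-1}+C\beta)A_{X,\Delta}(v)+(1+C\beta)\delta_{\rm geo}^{-1}\,\beta v(\Gamma),\tag{6}$$
which is the lower bound.

**Upper bound.** The subspace $M$ and (5), which need no hypothesis on $\Theta$, give
$$\frac{\operatorname{vol}(L_\beta-xv)}{\operatorname{vol}L_\beta}\ge(1-C\beta)\frac{\operatorname{vol}(L-xw)}{\operatorname{vol}L}.\tag{7}$$
Hence $\limsup\delta_\beta\le\delta_Z$, as in [FLSZZ].

Now let $v$ be trivial on $K$, and let $x<T(H_K;v)$. Apply Fujita approximation to $H_K-xv$, and extend the resulting sections to $X$ after twisting by $f^*L$. On a model of $X$ we obtain a nef $\mathbb Q$-divisor $N$ with $H+cf^*L-xv-N$ effective and $N_K^d\ge\operatorname{vol}(H_K-xv)-\varepsilon$. Thus
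$$\operatorname{vol}(L_\beta-\beta xv)\ge\big((1-c\beta)f^*L+\beta N\big)^n\ge\tbinom nd(1-c\beta)^m\beta^d(L^m)(N_K^d).$$
By Fatou's lemma, $\liminf\beta^{-1}S(L_\beta;v)\ge S(H_K;v)$. So $\limsup\delta_\beta\le\delta_{\rm gen}$, and Theorem A is proved. ∎

**The criterion in Theorem B.** Necessity and the instability statement follow from Theorem A.

Conversely, suppose $\delta_Z,\delta_{\rm gen}>1$. Inequality (4) over $\overline K$ shows that $S(H_K;v)\le S(H_K;v_0)+Ca(v)$ whenever $v$ is trivial on $K$. Hence the log Fano pair $(X_K,\Delta_K-\beta\Gamma_K)$ satisfies $A\ge S$ for small $\beta$. By Zhuang [Z], this inequality persists over $\overline K$. So $\delta_{\rm geo}\ge1$.

Take $1-\varepsilon$ times (6) plus $\varepsilon$ times (3):
$$S(L_\beta;v)\le(\delta_Z^{-1}+C\varepsilon+C\beta)A_{X,\Delta}(v)+(1+C\beta)(1-\varepsilon+\varepsilon\delta_{\rm gen}^{-1})\,\beta v(\Gamma).$$
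For a small fixed $\varepsilon$, this gives $\liminf\delta_\beta>1$. A log Fano pair with $\delta>1$ has a unique Kähler–Einstein metric [LTW, BBEGZ]. For $(X,D)$ smooth, it is an edge metric [JMR, GP].

For $D$ smooth and irreducible, the only lc place is $D$, and $S(D_K;D_K)=1/(d+1)$. If $d\ge2$, then $D_{\overline K}$ is smooth and ample, hence irreducible. So $\delta_{\rm geo}=d+1$ as well.

**The $\alpha$-invariant.** First let $(X,\Delta)$ be klt and $\Gamma=0$. Put $T=T(L_\beta;v)$, so that $T\le Ca(v)$, and put $T_0=T(L;w)$. The left side of (7) is at least $(1-x/T)^n$ for $x\le T$. Use this bound for $x>T_0$ and (7) for $x\le T_0$, then compare with (2). We get
$$(T-T_0)_+^{n+1}\le C\beta\,a(v)^{n+1}.$$
Hence $\liminf\alpha(X,\Delta;L_\beta)\ge\alpha(X,\Delta;f^*L)$.

Now let $(X,D)$ be smooth with $d\ge2$, and let $c$ be smaller than the minimum in (iv). An effective $B\sim_{\mathbb Q}L_\beta$ has the form $bD+B'$, with $b\le\beta$, $B'\sim_{\mathbb Q}L_{\beta-b}$ and $D\not\subset\operatorname{Supp}B'$. By the klt case, $(X,cB')$ and $(D,cB'|_D)$ are lc for small $\beta$. By inversion of adjunction, $(X,D+cB')$ is lc. So $(X,(1-\beta)D+cB)$ is lc.

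For the opposite bound, test with $B=\beta D+f^*G$, where $G\sim_{\mathbb Q}L$ is effective, and let $\beta\to0$. This suffices because $D\to Z$ has connected fibres, so every effective anticanonical $\mathbb Q$-divisor on $D$ comes from $Z$. Theorem B is proved. ∎

## 4. The metric on the base

From now on the hypotheses of Theorem C hold.

Let $\theta_Z\in c_1(L)$ be a multiple of the Fubini–Study form of a complete embedding. Put $\theta=f^*\theta_Z$ and $\theta_\beta=\theta+\beta\eta$. Changing the metric on $\mathcal O(D)$ changes $\tau$ only by $O(\beta)$, so we may assume that $\eta+C_0\theta$ is Kähler for some $C_0$.

Let $\Omega$ be the volume form on $X\setminus D$ with $\operatorname{Ric}\Omega=\theta$ and $e^{-t}\Omega$ smooth and positive on $X$. Its residue $\nu_D$ is a volume form on $D$ with $\operatorname{Ric}\nu_D=\theta$. Normalize it to have mass $1$, and put $\nu_Z=f_*\nu_D$.

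We write $\operatorname{MA}$ for Monge–Ampère measures normalized to mass $1$. A *subgeodesic* means a bounded family of potentials, Lipschitz in $s\in[0,1]$, that is jointly plurisubharmonic (psh) in the point and in $\zeta$, where $s=\operatorname{Re}\zeta$.

**Lemma 5.**

(a) *There is a bounded $\theta_Z$-psh function $\psi$ with $\operatorname{MA}(\psi)=e^{-\psi}\nu_Z$. The form $\omega_Z=\theta_Z+dd^c\psi$ is Kähler on $Z^\circ$ and satisfies $\operatorname{Ric}\omega_Z=\omega_Z+\omega_{WP}$ there.*

(b) *If $\psi_s$ is a subgeodesic with $\psi_0=\psi$ and $\int e^{-\psi_s}\nu_Z$ constant, then $\psi_s=\psi$.*

*Proof.* We first describe $\nu_Z$. Let $\sigma$ be a generator of $K_D+f^*L$.

*Case 1: $d=1$ or $H^{0,1}(D)\ne0$.* If $d=1$, the residues at the two points of $D_z$ are opposite, so $\sigma^2$ descends to $Z$.

If $d\ge2$, take a nonzero holomorphic $1$-form $\vartheta$ on $D$. It is nonzero on general fibres because $Z$ is rationally connected, and the Lefschetz theorem then forces $d=2$. So $\sigma=\vartheta\wedge f^*\gamma$ for a rational section $\gamma$ of $K_Z+L$, and $\int_{D_z}i\vartheta\wedge\bar\vartheta$ is constant.

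Either way, $\nu_Z$ is the adapted measure [BBEGZ] of a pair $(Z,B)$ with $-(K_Z+B)\sim_{\mathbb Q}L$. The pair is klt since $\nu_Z$ is finite. The coefficient of a prime divisor $P$ in $B$ is $1-\operatorname{lct}(D;f^*P)\ge0$, computed over the generic point of $P$. So $(Z,B)$ is log Fano.

*Case 2: $d\ge2$ and $H^{0,1}(D)=0$.* Pass to smooth models $D'\to Z'$, unchanged over $Z^\circ$ and with snc discriminant. Then $f_*K_{D'/Z'}$ is a line bundle. Its $L^2$ metric $e^{-\psi^-}$ is locally integrable and has psh weight [PT].

In both cases, $\nu_Z=e^{\psi^+-\psi^-}dV$ on a resolution, where $\psi^\pm$ are quasi-psh and $\psi^+$ has analytic singularities. Let $P=\{x=0\}$ be a divisor over $Z$. By adjunction, $|x|^{-2c}\nu_Z$ is integrable near a general point of $P$ for all $c<A_Z(P)$. So the invariant $\delta_{\nu_Z}$ of Darvas–Zhang is at least $\delta_Z>1$.

The functional $-\log\int e^{-\psi}\nu_Z$ is convex along psh paths, by [B2, Theorem 1.1] applied on $D$. By [DZ, Theorem 1.5 and §5], convexity and $\delta_{\nu_Z}>1$ imply that the Ding functional is proper and has a bounded minimizer solving the equation. The minimizer is smooth on $Z^\circ$ by [BBEGZ, Appendix B]. Taking $dd^c\log$ of the equation proves (a).

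For (b), we claim that $\theta_Z+dd^c\psi_s$ lies in the orbit of $\omega_Z$ under a connected linear algebraic group $G\subset\operatorname{Aut}(Z,L)$ that permutes the minimizers.

- In Case 2 this is [B2, Theorem 1.2] applied on $D$, with $G$ the image of $\operatorname{Aut}^0(D)$.
- In Case 1, convexity forces $\psi_s$ to equal the geodesic with the same endpoints, which dominates it. The claim is then the log Fano version of the same theorem [BBEGZ, §5 and Appendix C].

By properness, the potentials of $g^*\theta_Z$, $g\in G$, have bounded energy. If $G\ne1$, some sequence in $G$ converges projectively to a singular matrix $g$. The limit potential $\log(|gz|/|z|)$ has finite energy, hence no poles. So $g$ induces a finite surjection $Z\to Z$. This is impossible, since $Z$ spans the projective space. Thus $G=1$, and (b) follows. ∎

## 5. The collapsed limit

Let $\nu_\beta$ be the probability measure proportional to $\beta e^{-\tau}\Omega$. The normalizing factor tends to $1$. Let $E$ be the Monge–Ampère energy of $\theta_\beta$, and put
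$$\mathcal L(\varphi)=-\log\int e^{-\varphi}\nu_\beta,\qquad \mathcal D=\mathcal L-E.$$
The KEE equation is $\operatorname{MA}(\varphi)=e^{\mathcal L(\varphi)-\varphi}\nu_\beta$.

**Lemma 6.** *There are $\alpha,C,T_0>0$ with the following property. Let $\varphi$ be $\theta_\beta$-psh with $\sup\varphi=0$, where $0<\beta\le1$, and put $N(T)=\sup_{t=T}\varphi$. Then*
$$\int_{|t-T|\le1}e^{\alpha|\varphi-N(T)|}\,\Omega\le C\quad(T\ge T_0),\qquad \int_X e^{-\alpha\varphi}\nu_\beta\le C.$$
*This also holds when $Z$ is a point.*

*Proof.* All such $\varphi$ are psh with respect to one fixed Kähler form. So $\sup_{t\le T_0}\varphi\ge-C$, and the second estimate is standard on $\{t\le T_0\}$.

The function $\varphi+\tau$ is psh on the fibres of $X\setminus D\to Z$, which are affine of positive dimension. By the maximum principle, $\sup_{t\le T}(\varphi+\tau)=N(T)+\beta T$. The maximum principle on discs transverse to $D$ gives $\sup_{t\ge T}\varphi\le N(T)+C$. Hence $N(T)\ge-C-\beta T$, and $\varphi-N(T)\le C$ on $\{t\ge T-3\}$.

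Use coordinates $(y,\log x)$, where $D=\{x=0\}$. The shell $\{|t-T|\le1\}$ is connected. It is covered by boundedly many coordinate balls of fixed size, with uniform overlaps, on which $\Omega$ is comparable to Lebesgue measure. The function $\varphi-N(T)$ vanishes at some point of the shell. Hörmander's estimate [Hö, Theorem 4.4.5], propagated from ball to ball, gives the first inequality.

Summing it with weights $\beta e^{-\beta T}e^{\alpha\beta T}$, where $\alpha\le1/2$, gives the second. ∎

For uniformly bounded functions $g_\beta$ on $X$ and a function $g$ on $D\times(0,\infty)$, write $g_\beta\rightsquigarrow g$ if, in charts along $D$, $g_\beta\to g$ locally in measure as functions of $(y,\arg x,-\beta\log|x|^2)$. Approximating $g$ by continuous functions shows that this is independent of the charts. It implies $\int g_\beta\,\nu_\beta\to\int g\,e^{-\tau}d\tau\,\nu_D$.

**The model.** Put $\chi_\beta=(1-C_0\beta)f^*\psi+U(\tau)-\tau$. It is uniformly bounded. It is $\theta_\beta$-psh because, off $D$,
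$$\theta_\beta+dd^c\chi_\beta=(1-C_0\beta)f^*\omega_Z+\beta(C_0\theta+U'\eta)+U''d\tau\wedge d^c\tau.\tag{8}$$

Over $Z^\circ$, use the coframe consisting of the base differentials, $\beta^{1/2}$ times the differentials along $D_z$, and $\partial\tau$. On compact sets of $(z,\tau)\in Z^\circ\times(0,\infty)$, the form (8) tends to the block diagonal form $(\omega_Z,\,U'\eta|_{D_z},\,U'')$. So the density of $\operatorname{MA}(\chi_\beta)$ converges there to that of the probability measure proportional to $e^{-U}d\tau\otimes(\omega_Z^m\wedge\eta^{d-1})$. In particular, no mass escapes.

Let $\mu_\infty$ be the probability measure proportional to $e^{-\psi-U}d\tau\,\nu_D$. We conclude that
$$\int g_\beta\operatorname{MA}(\chi_\beta)\to\int g\,\mu_\infty\tag{9}$$
whenever $g_\beta\rightsquigarrow g$ and $g$ is locally constant along the fibres $D_z$.

**Proposition 7.** *Let $\varphi_\beta$ be uniformly bounded $\theta_\beta$-psh functions, with $\beta\to0$. Suppose $E(\varphi_\beta)=E(\chi_\beta)$ and $\mathcal D(\varphi_\beta)\le\mathcal D(\chi_\beta)$. Then $\varphi_\beta-\chi_\beta\rightsquigarrow0$.*

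*Proof.* Let $\varphi_{\beta,s}$ be the geodesic from $\chi_\beta$ to $\varphi_\beta$. It is uniformly Lipschitz in $s$. Along it, $E$ is constant and $\mathcal L$ is convex [B2, BBEGZ]. So $\mathcal L(\varphi_{\beta,s})\le\mathcal L(\chi_\beta)$.

*Step 1: a limit path.* In a chart, add a local potential of $\theta$ to $\varphi_{\beta,s}+\tau$. The result is psh. Its means over the circles $|x|^2=e^{-\sigma/\beta}$ are psh in $(y,\sigma+i\sigma',\zeta)$ and locally uniformly bounded. So they subconverge in $L^1_{\rm loc}$.

For fixed $(y,s)$, apply Caccioppoli's inequality on the cylinder with coordinate $\log x$, using a cutoff in $\sigma$. It bounds the Dirichlet integral over a compact range of $\sigma$ by $C\beta$. By Poincaré's inequality on circles, the function minus its circle mean tends to $0$ in measure.

Thus, along a subsequence, $\varphi_{\beta,s}\rightsquigarrow u_s-\tau$ for all $s$. The limit $u$ is $\theta$-psh in $(y,\tau+i\tau',\zeta)$ and Lipschitz in $s$, and $u_0=\psi+U$. By the maximum principle, $u$ is locally constant along each $D_z$.

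If $d\ge2$, then $u_s$ is a function of $z$ and of $\sigma=\tau\in I=(0,\infty)$.

If $d=1$, then locally over $Z^\circ$ the space $X\setminus D$ is a product with $\mathbb C^*$. Circle means on all of $\mathbb C^*$ show that the two sheets glue to a psh function of $\sigma=\pm\tau\in I=\mathbb R$.

*Step 2: the limit functional is constant.* The function $\ell(s)=-\log\int e^{-u_s}d\tau\,\nu_D$ is convex, and $\ell\le\ell(0)$. Concavity of $E$ gives $\int(\varphi_{\beta,s}-\chi_\beta)\operatorname{MA}(\chi_\beta)\ge0$. By (9), $\int(u_s-u_0)\mu_\infty\ge0$. Hence $\ell'(0^+)\ge0$, and $\ell$ is constant.

*Step 3: rigidity.* Put
$$\psi_s(z)=-\log\int_Ie^{-u_s(z,\sigma)}d\sigma+\log\int_Ie^{-U(|\sigma|)}d\sigma.$$
By Berndtsson's complex Prékopa theorem [B1], this is a subgeodesic over $Z^\circ$. Being bounded, it extends over $Z$. Since $\ell$ is constant, Lemma 5(b) gives $\psi_s=\psi$.

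For each $z$, the function $u_s(z,\sigma)$ is convex in $(s,\sigma)$, and we now have equality in the Prékopa–Leindler inequality. By its equality case [Du],
$$u_s(z,\sigma)=u_0(z,\sigma-s\,b(z)),\qquad I+b(z)=I.$$
If $d\ge2$, this forces $b=0$.

If $d=1$, Kiselman's minimum principle shows that
$$\inf_\sigma(u_s-\sigma/2)=\psi-sb/2+\text{const}$$
is $\theta_Z$-psh in $(z,\zeta)$. Its $\zeta\bar\zeta$-derivative vanishes, so its mixed derivatives vanish too, and $b$ is locally constant. But $b$ changes sign when the sheets are exchanged, and $D$ is irreducible. So $b=0$ again. ∎

**Proof of Theorem C(1).** Let $\mathcal R\varphi$ solve $\operatorname{MA}(\mathcal R\varphi)=e^{\mathcal L(\varphi)-\varphi}\nu_\beta$. Jensen's inequality and concavity of $E$ give
$$\mathcal L(\mathcal R\varphi)-\mathcal L(\varphi)\le\int(\mathcal R\varphi-\varphi)\operatorname{MA}(\mathcal R\varphi)\le E(\mathcal R\varphi)-E(\varphi).$$
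So $\mathcal D(\mathcal R\varphi)\le\mathcal D(\varphi)$, with equality only if $\mathcal R\varphi-\varphi$ is constant.

Choose $B$ with $e^{\mathcal L(\chi_\beta)-\chi_\beta}\le B-1$ for all small $\beta$. The uniform Kołodziej estimate [DGG, Theorem A] bounds $\operatorname{osc}\mathcal R\varphi$ in terms of $n$, the constants of Lemma 6, and the $L^2(\nu_\beta)$ norm of the density. So there is $R$, independent of $\beta$ and at least $\operatorname{osc}\chi_\beta$, such that
$$\|e^{\mathcal L(\varphi)-\varphi}\|_{L^2(\nu_\beta)}\le B\ \Longrightarrow\ \operatorname{osc}\mathcal R\varphi\le R.$$

Consider the set of $\theta_\beta$-psh functions, modulo constants, with $\operatorname{osc}\varphi\le R$ and $\mathcal D(\varphi)\le\mathcal D(\chi_\beta)$. It is nonempty and compact. By Proposition 7, for small $\beta$ all its members satisfy the $L^2$ bound above. So $\mathcal R$ preserves the set.

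The functional $\mathcal D$ is lower semicontinuous, and a minimizer on this set must be fixed by $\mathcal R$. It is therefore the KEE potential $\varphi_\beta$. Normalizing by $E(\varphi_\beta)=E(\chi_\beta)$, we obtain
$$|\varphi_\beta|\le C,\qquad \varphi_\beta\rightsquigarrow\psi+U-\tau.\tag{10}$$

It remains to pass from (10) to convergence on $X$. Put $M_\beta(z)=\sup_{X_z}\varphi_\beta$. The function $(\varphi_\beta-M_\beta)/\beta$ is $\eta$-psh on $X_z$, so its $L^1$ norm is bounded, locally uniformly on $Z^\circ$.

Integrate it by parts against $(\eta+dd^c\max\{-t,-T\})\wedge\eta^{d-1}$. This shows that its mean on $\{t=T\}$ is at least $-C(1+T)$. Average over $\tau\le\varepsilon$, use (10), and let $\varepsilon\to0$. We get $M_\beta\to\psi$ in measure. Hence $\varphi_\beta\to f^*\psi$ in $L^1(X)$. ∎

**Proof of Theorem C(2).** Choose a compact set $Z_1\subset Z^\circ$ over which $\mu_\infty$ has mass at least $1-\varepsilon'$.

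We may choose $\eta$ to be Ricci-flat on $D_z$ for $z\in Z_1$. Indeed, $\rho+C|s_D|^2$ is strictly $\eta$-psh on the fibres of $X$ near $D$. Extend it by a regularized maximum with $C'-t/2$, multiply by a cutoff on $Z^\circ$, and enlarge $C_0$.

Let $\omega'$ be the form (8) for this choice. It equals $(1+o(1))\widehat\omega_\beta$ over $Z_1$, on compact ranges of $\tau\in(0,\infty)$. Let $\mathsf A$ and $\mathsf G$ be the arithmetic and geometric means of its eigenvalues with respect to $\omega_\beta$.

The two forms are cohomologous, so $\int\mathsf A\operatorname{MA}(\varphi_\beta)=1$. By (10) and the KEE equation, $\mathsf G\to1$ in measure over $Z_1$. Hence
$$\limsup\int(\mathsf A-\mathsf G)\operatorname{MA}(\varphi_\beta)\le\varepsilon'.$$
Where both means are close to $1$, so are all the eigenvalues. Since $\varepsilon'$ is arbitrary, the claim follows. ∎

## 6. The Tian–Yau limit

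A compact subset of $X\setminus D$ carries only a proportion $O(\beta)$ of the volume. So part (3) of Theorem C needs a finer argument than part (2).

Let $F$ be a Fano manifold of dimension $d$ with a smooth anticanonical divisor $D_F$. Choose $\eta>0$ Ricci-flat on $D_F$. Let $\Omega_F$ be the Calabi–Yau volume form on $F\setminus D_F$, normalized by
$$\Omega_F=(1+O(e^{-t/2}))\,\tfrac d{d+1}\,\eta^{d-1}\wedge dt\wedge d^ct.$$
The Tian–Yau metric solves $\omega_{TY}^d=\Omega_F$. For $d\ge2$, after adding a constant to $t$, it has a global potential equal to $(\frac d{d+1}t)^{1+1/d}$ plus a term that decays like $e^{-c\sqrt t}$ with all derivatives ([TY]; [HSVZ, §3]).

**Proposition 8.** *Let $u_\beta$, with $\beta\to0$, be smooth strictly psh functions on $F\setminus D_F$ with $|u_\beta-\tau|\le C$. Put $\omega=\beta^{-1-1/d}dd^cu_\beta$ and $\omega^d=g\,\Omega_F$. Suppose that:*

- (a) $g\le Ce^{-\tau}$;
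- (b) $\beta\int(|g-e^{-U}|+|u_\beta-U|e^{-\tau})\,\Omega_F\to0$;
- (c) $\int_{\tau\le1}|\nabla g|^2_\omega\,\Omega_F\le C\beta^{1/d}$.

*Then $\omega\to\omega_{TY}$ in $L^1_{\rm loc}(F\setminus D_F)$.*

*Proof.* Fix a small $\varepsilon>0$. The symbol $o(1)$ refers to $\beta\to0$ with all other parameters fixed.

*Step 1: the density tends to $1$.* Integrate by parts against a cutoff in $\tau$, and use (b) together with $U=O(\tau^{1+1/d})$. This gives
$$\int_{\tau\le3\varepsilon}\omega\wedge\eta^{d-1}\le\beta^{-1/d}\big(C\varepsilon^{1/d}+o(1)\big).$$
Since $e^{-t}\Omega_F\le C\eta^d$, Cauchy–Schwarz and (c) give
$$\int_{\tau\le3\varepsilon}e^{-t/2}|\nabla g|_\eta\,\Omega_F\le C\varepsilon^{1/(2d)}+o(1).\tag{11}$$

Identify $\{t\ge T_0\}$ with the product of a circle bundle and $[T_0,\infty)$, so that $|\partial_t|_\eta\le Ce^{-t/2}$. By (11), the mean of $|g-1|$ on the level sets of $t$ has total variation at most $C\varepsilon^{1/(2d)}+o(1)$ on $[T_0,3\varepsilon/\beta]$. By (b), its average over that range is at most $C\varepsilon+o(1)$. So it is at most $C\varepsilon^{1/(2d)}+o(1)$ throughout the range.

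Since $\varepsilon$ is arbitrary, (11) and Poincaré's inequality now give $g\to1$ in $L^1_{\rm loc}$. This settles $d=1$. Assume from now on that $d\ge2$.

*Step 2: a comparison metric.* Fix a large integer $T$. We write $\epsilon_T$ for quantities that tend to $0$ as $T\to\infty$, uniformly in $\beta$.

Divide $F\setminus D_F$ into the core $\{t\le T\}$ and the cells $\{j\le t\le j+1\}$, $j\ge T$. Let $\bar g$ be the $\Omega_F$-mean of $g$ on each piece. By Step 1, $\frac12\le\bar g\le2$ on every piece meeting $\{\tau\le2\varepsilon\}$.

On the core, let $v$ be $\bar g^{1/d}$ times the Tian–Yau potential, with its decaying term cut off on $[T-1,T]$. Continue $v$ as a $C^1$ convex function of $t$ with $(v'^{\,d})'=\frac d{d+1}\bar g$. Then $\bar\omega=dd^cv$ is positive, and
$$\bar\omega^d=(\bar g+r)\Omega_F,\qquad\|r\|_{L^1(\Omega_F)}+\|r\|_{\infty}\le\epsilon_T.$$

Comparing total masses gives $v'(\infty)^d=\beta^{-1}+O(\epsilon_T)$. Multiply $v$ by a constant $1+O(\beta\epsilon_T)$ so that $v'(\infty)=\beta^{-1/d}$. The bound on $r$ persists. On the pieces meeting $\{\tau\le2\varepsilon\}$, the form $\bar\omega$ is uniformly comparable to $\omega_{TY}$.

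*Step 3: an energy estimate.* Put $h=\beta^{-1-1/d}u_\beta-v$. By (a), $|h|\le C\beta^{-1-1/d}$.

Apply Lemma 6 on $F$, with angle parameter $1$, to the $\eta$-psh function $(u_\beta-\tau)/\beta$. It shows that on each piece, $h$ is within $C_T\beta^{-1/d}$ of a constant in $L^2$. By (a) and (b), the sum over all pieces of $\|g-\bar g\|_{L^2}$ is $o(1/\beta)$. Therefore
$$\sum_{i=0}^{d-1}\int dh\wedge d^ch\wedge\omega^i\wedge\bar\omega^{d-1-i}=\int h\,(\bar g-g+r)\,\Omega_F\le\beta^{-1-1/d}(\epsilon_T+o(1)).\tag{12}$$

*Step 4: localization.* Put $q=\omega^d/\bar\omega^d$. Define the defect $\mathsf e$ by
$$\mathsf e\,\Omega_F=\omega\wedge\bar\omega^{d-1}-q^{1/d}\bar\omega^d.$$
It is nonnegative by the arithmetic–geometric mean inequality. With $P=\sum_{i=0}^{d-2}(d-1-i)\,\omega^i\wedge\bar\omega^{d-2-i}$, we have the identity
$$\mathsf e\,\Omega_F=\Big(1+\frac{q-1}d-q^{1/d}\Big)\bar\omega^d-\frac1d(dd^ch)^2\wedge P.$$

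Let $\kappa(\tau)$ be a cutoff equal to $1$ for $\tau\le\varepsilon$ and to $0$ for $\tau\ge2\varepsilon$. Then $\pm dd^c\kappa\le C_\varepsilon\beta^{1+1/d}\bar\omega$. Also
$$\int\kappa\,(dd^ch)^2\wedge P=-\int dd^c\kappa\wedge dh\wedge d^ch\wedge P.$$
So (12) gives
$$\int\kappa\,\mathsf e\,\Omega_F\le C\int\kappa\,(g-\bar g)^2\,\Omega_F+C_\varepsilon\epsilon_T+o(1).\tag{13}$$

*Step 5: absorption.* By Step 1, the core contributes $o(1)$ to the right side of (13).

The cells have uniformly bounded geometry for $\eta_{\rm cyl}=\eta+dt\wedge d^ct$. On those meeting the support of $\kappa$,
$$\omega\le C(1+\mathsf e)\bar\omega\le C(1+\mathsf e)(\varepsilon/\beta)^{1/d}\eta_{\rm cyl}.$$
Put $\gamma=(\varepsilon/\beta)^{1/(2d)}|\nabla g|_\omega$. Then $|\nabla g|_{\rm cyl}\le C(\gamma+\gamma\sqrt{\mathsf e})$, and (c) gives $\int_{\tau\le1}\gamma^2\,\Omega_F\le C\varepsilon^{1/d}$.

On a cell, $|g-\bar g|$ is dominated by the integral of $|\nabla g|_{\rm cyl}$ against a kernel that is bounded on both $L^1$ and $L^2$. Since $g$ is bounded, it follows that
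$$\int_{\rm cell}(g-\bar g)^2\,\Omega_F\le C\int_{\rm cell}(\gamma^2+\gamma\sqrt{\mathsf e})\,\Omega_F.$$

Now sum over the cells. The function $\kappa$ varies by at most $C_\varepsilon\beta$ on each cell, and $\int\mathsf e\,\Omega_F\le\int\omega\wedge\bar\omega^{d-1}=O(1/\beta)$. So $J=\int\kappa\,\mathsf e\,\Omega_F$ satisfies
$$J\le C\varepsilon^{1/d}+C(\varepsilon^{1/d}J)^{1/2}+C_\varepsilon\epsilon_T+o(1).$$
Hence $J\le C\varepsilon^{1/d}+C_\varepsilon\epsilon_T+o(1)$.

On a fixed compact set, $\bar\omega\to\omega_{TY}$ and $g\to1$. Let $\beta\to0$, then $T\to\infty$, then $\varepsilon\to0$. Both the arithmetic and the geometric mean of the eigenvalues of $\omega$ relative to $\omega_{TY}$ tend to $1$ in $L^1_{\rm loc}$. Hence $\omega\to\omega_{TY}$ in $L^1_{\rm loc}$. ∎

**Proof of Theorem C(3).** We verify the hypotheses of Proposition 8 on most fibres. Traces, gradients and Laplacians are now taken with respect to $\omega_\beta$.

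Since $\operatorname{Ric}\omega_\beta\ge0$, the Chern–Lu inequality gives $\Delta\log\operatorname{tr}\theta\ge-C\operatorname{tr}\theta$ off $D$. For a large fixed $B$ and any $0<\epsilon<\beta$,
$$\Delta(\log\operatorname{tr}\theta-B\varphi_\beta-\epsilon t)\ge\operatorname{tr}\theta-Bn.$$
The function in brackets attains its maximum off $D$, because $\omega_\beta$ is an edge metric. Letting $\epsilon\to0$ and using (10), we get $\theta\le C\omega_\beta$.

Put $u=\varphi_\beta+\tau$. Then $\Delta u=n-\operatorname{tr}\theta$ is bounded. Testing against $(c-u)_+$ gives $\int_{u\le c}|\nabla u|^2\operatorname{MA}(\varphi_\beta)\le C_c$.

Let $z_1,\dots,z_m$ be coordinates on a small ball in $Z^\circ$, and put $\varrho=|dz_1\wedge\dots\wedge dz_m|^2_{\omega_\beta}$. This function is bounded, and it is subharmonic by Bochner's formula. Apply Caccioppoli's inequality, using as cutoff the product of $(c-u)_+$ and a cutoff on the ball. Over a smaller ball we get
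$$\int_{\tau\le1}\big(|\nabla\varrho|^2+|\nabla u|^2\big)\operatorname{MA}(\varphi_\beta)\le C.\tag{14}$$

On the fibre $X_z$, take $u_\beta=u-\psi(z)$. By the KEE equation, $g=c_\beta(z)\,\varrho\,e^{-u}$, with $c_\beta$ locally uniformly bounded. This gives (a).

By (10), Theorem C(2) and Fubini's theorem, every sequence $\beta\to0$ has a subsequence along which (b) holds for almost every $z$.

By (14) and Chebyshev's inequality, for each $\beta$ condition (c) holds with constant $M$ outside a set of $z$ of measure at most $C/M$.

For each $z$, apply Proposition 8 to those $\beta$ for which (c) holds with constant $M$. Use dominated convergence in $z$, and then let $M\to\infty$. This gives convergence in measure. ∎

## References

- [B1] B. Berndtsson, *Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions*, Math. Ann. 312 (1998).
- [B2] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, arXiv:1303.4975.
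- [BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, arXiv:1111.7158.
- [BG] O. Biquard, H. Guenancia, *Degenerating Kähler–Einstein cones, locally symmetric cusps, and the Tian–Yau metric*, Invent. Math. 230 (2022).
- [CR] I. Cheltsov, Y. Rubinstein, *Asymptotically log Fano varieties*, Adv. Math. 285 (2015).
- [CRZ] I. Cheltsov, Y. Rubinstein, K. Zhang, *Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces*, arXiv:1807.07135.
- [DGG] E. Di Nezza, V. Guedj, H. Guenancia, *Families of singular Kähler–Einstein metrics*, arXiv:2003.08178.
- [Du] S. Dubuc, *Critères de convexité et inégalités intégrales*, Ann. Inst. Fourier 27 (1977).
- [DZ] T. Darvas, K. Zhang, *Twisted Kähler–Einstein metrics in big classes*, arXiv:2208.08324.
- [F1] K. Fujita, *On log K-stability for asymptotically log Fano varieties*, arXiv, 2015.
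- [F2] K. Fujita, *On the uniform K-stability for some asymptotically log del Pezzo surfaces*, arXiv:1907.04998.
- [FLSZZ] K. Fujita, Y. Liu, H. Süß, K. Zhang, Z. Zhuang, *On the Cheltsov–Rubinstein conjecture*, arXiv:1907.02727.
- [GP] H. Guenancia, M. Păun, *Conic singularities metrics with prescribed Ricci curvature*, arXiv:1307.6375.
- [H] M. Hattori, *On K-stability of Calabi–Yau fibrations*, arXiv:2203.11460.
- [Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*.
- [HSVZ] H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, *Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface*, J. Amer. Math. Soc. 35 (2022).
- [JMR] T. Jeffres, R. Mazzeo, Y. Rubinstein, *Kähler–Einstein metrics with edge singularities*, Ann. of Math. 183 (2016).
- [LTW] C. Li, G. Tian, F. Wang, *The uniform version of Yau–Tian–Donaldson conjecture for singular Fano varieties*, Peking Math. J. 5 (2022).
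- [PT] M. Păun, S. Takayama, *Positivity of twisted relative pluricanonical bundles and their direct images*, J. Algebraic Geom. 27 (2018).
- [TY] G. Tian, S.-T. Yau, *Complete Kähler manifolds with zero Ricci curvature I*, J. Amer. Math. Soc. 3 (1990).
- [Z] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021).
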